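# Privacy-Preserving Summaries of Geometric Data at Nearly Unlimited Precision

Claude

*Autonomous unpublished manuscript*

## Abstract

We study differentially private summaries of point sets in $\mathbb R^d$ that preserve the number of points in every ball, halfspace or other geometric region. If records come from a universe of $N$ points, known methods need a database whose size grows like a power of $\log N$, that is, polynomially in the bit length of the coordinates. The known lower bound is only $\Omega(\log^*N)$.

We close this gap. For every semialgebraic family of regions, $\tilde O(\log^*N)$ records suffice to release accurate synthetic data, with the remaining factor polynomial in the dimension, the number of parameters of a region and the inverse error. We obtain the same dependence on $N$ for proper agnostic learning. For every family definable in an o-minimal structure, the cost of sanitization is either $O(1)$ or $\tilde\Theta(\log^*N)$. We also give a substitute for the exponential mechanism whose error is governed by the geometric complexity of the score and is almost independent of the precision.

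## 1 Introduction

A histogram tells an analyst how many records lie in a region of space. Chawla, Dwork, McSherry and Talwar [9] asked how much of this information can be published when the records are points of $\mathbb R^d$. Balls are central to their account: privacy is defined by counting the records in a ball, and accuracy is measured by the radius a ball needs to capture $t$ records. Their recursive histograms adapt to the scale of the data, but are proved private only for well-rounded distributions and limited auxiliary information.

Differential privacy [12] removed both restrictions, and Blum, Ligett and Roth [6] showed that a private synthetic database can preserve all ball counts. The price is discretization. Records must come from a finite universe of size $N$, and the number of records required grows with $\log N$. Some dependence on $N$ is unavoidable, because even intervals on a line require $\Omega(\log^*N)$ records [8]. On the line this bound is essentially attained [10]. For balls and halfspaces in two or more dimensions, every earlier upper bound that we know of grows like a power of $\log N$.

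We show that the lower bound has the correct dependence on $N$, in every dimension and for all the usual families of regions. Up to factors independent of the precision, sanitizing geometric data reduces to privately finding a number between the minimum and maximum of a list.

### 1.1 Summary of Results

**The Setting.** A universe is a public set $\mathcal X\subset\mathbb R^d$ of $N\ge4$ points, for example all vectors with $b$-bit coordinates. A database is a tuple $X\in\mathcal X^n$. Two databases are *neighbors* if they differ in one record. An algorithm $A$ is $(\varepsilon,\delta)$-*private* if
$$\Pr[A(X)\in E]\le e^\varepsilon\Pr[A(X')\in E]+\delta$$
for all neighbors $X,X'$ and events $E$. Throughout, $0<\varepsilon,\delta,\alpha<1/2$.

A *range family* consists of sets $c_w\subseteq\mathbb R^d$ indexed by $w\in\mathbb R^k$. We write $c_w(X)$ for the fraction of $X$ in $c_w$. The family is *semialgebraic of complexity* $(k,s,D)$ if "$x\in c_w$" is a Boolean combination of sign conditions on $s$ polynomials in $(x,w)$ of degree at most $D$.

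Examples include balls, halfspaces, ellipsoids, polytopes with a given number of facets, and unions of these. The positive regions of a ReLU network with $W$ weights form such a family, with $k=W$ and $\log(sD)=O(W)$.

**Notation.** Logarithms are to base 2. The function $\log^*$ counts how often $\log$ must be applied to reach a value at most 1. The notation $\tilde O$ hides factors polynomial in $\log(1/\delta)$, $\log(2sD)$ and the logarithms of the quantities displayed inside it.

**Definition 1.1.** *An* $\alpha$-sanitizer *outputs a finite multiset $Y\subset\mathbb R^d$ such that, for every database $X$, with probability at least $0.95$,*
$$|c_w(Y)-c_w(X)|\le\alpha\qquad\text{for all }w\in\mathbb R^k .$$

**Synthetic Data.** Our main result is the following.

**Theorem 1.1.** *For every semialgebraic family of complexity $(k,s,D)$ and every universe of $N$ points in $\mathbb R^d$, there is an $(\varepsilon,\delta)$-private $\alpha$-sanitizer whenever*
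$$n\ \ge\ \frac1\varepsilon\cdot\mathrm{poly}\Big(d,\ k,\ \log(2sD),\ \frac1\alpha,\ \log\frac1\delta\Big)\cdot\log^*N\cdot(\log\log^*N)^2 .$$

Nothing is assumed about the distribution of the data, the separation of its points or its aspect ratio.

For balls, let $\rho_X(z,\tau)$ be the least radius of a closed ball around $z$ holding a $\tau$ fraction of $X$. This is the $t$-radius of [9] for $t=\tau n$. The theorem gives
$$\rho_X(z,\tau-\alpha)\le\rho_Y(z,\tau)\le\rho_X(z,\tau+\alpha)$$
simultaneously for all centers $z\in\mathbb R^d$ and all $\alpha<\tau\le1-\alpha$.

**Only Two Rates Occur.** The method does not depend on polynomials. It applies to any family definable in an o-minimal expansion of the real field [11]. This includes families defined using the exponential function [27], such as sigmoid networks.

**Theorem 1.2.** *Fix such a family, $\alpha<1/2$ and $\varepsilon<1/4$. Let $n(N)$ be the least $n$ for which every universe of $N$ points admits an $(\varepsilon,1/(50n^2))$-private $\alpha$-sanitizer for $n$ records. If the family has finite Littlestone dimension, then $n(N)=O(1)$. Otherwise*
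$$\Omega(\log^*N)\le n(N)\le\log^*N\cdot(\log\log^*N)^{O(1)} .$$

The last inequality is our contribution. The other two bounds follow from earlier work.

**Learning.** A proper agnostic learner receives independent examples from an arbitrary distribution on $\mathcal X\times\{0,1\}$. With probability at least $0.95$, it must return a range whose classification error is within $\alpha$ of the best in the family.

**Theorem 1.3.** *Every semialgebraic family of complexity $(k,s,D)$ has an $(\varepsilon,\delta)$-private proper agnostic learner using either of the following numbers of examples:*
$$\tilde O\Big(\frac{k^4(k+\log^*N)}{\alpha^2\varepsilon}\Big),\qquad \tilde O\Big(\frac{k}{\alpha^2}+\frac{2^{O(\log^*N)}\,k^{5/2}}{\alpha\varepsilon}\Big).$$

**Private Optimization.** All of these results use a single geometric property.

**Definition 1.2.** *Let $K\ge2$. A function $f:\mathbb R^p\to\mathbb R$ is* $K$-tame *if, for every $1\le i\le p$, $a\in\mathbb R^{i-1}$ and $v\in\mathbb R$, the set*
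$$\{t\in\mathbb R:\ f(a,t,b)>v\text{ for some }b\in\mathbb R^{p-i}\}$$
*has at most $K$ boundary points.*

A score has *sensitivity* $\sigma$ if each of its values changes by at most $\sigma$ between neighbors.

**Theorem 1.4.** *Let $q_X:\mathbb R^p\to\{0,\dots,n\}$ have sensitivity 1 and be $K$-tame for every $X\in\mathcal X^n$. There is an $(\varepsilon,\delta)$-private algorithm that, with probability at least $0.99$, outputs $\theta$ with*
$$q_X(\theta)\ \ge\ \max q_X-2^{O(\log^*N)}\cdot\tilde O\big(p^{3/2}\log(nK)/\varepsilon\big).$$

The exponential mechanism [19] instead pays for the logarithm of the number of candidates. As an example of Theorem 1.4, one can privately find a ball of a prescribed radius that contains all but $2^{O(\log^*N)}\tilde O(d^{5/2}\log n/\varepsilon)$ of the maximum possible number of records.

**Techniques.** We treat the synthetic database as one long real vector and choose its coordinates in order. The near-optimal values of a coordinate form a union of exponentially many intervals whose endpoints depend on the data. Methods based on convexity therefore do not apply.

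Binary search on the *value* of the coordinate would take a number of rounds that grows like $\log N$. We search on the *ranks of the endpoints* instead. Disjoint blocks of the database each propose the median of their own remaining endpoints, and we split at a private median of these proposals. Whichever side we keep, a constant fraction of the blocks lose half their endpoints. The search ends after $O(\log K)$ rounds, and $N$ enters only through the private medians.

All our bounds concern the number of records. We make no claim about running time, and private synthetic data is known to be computationally hard in high dimension [25].

### 1.2 Related Work

General sanitizers [6, 16] depend polynomially on $\log N$. Others depend polynomially on the Littlestone dimensions of the family and its dual [7, 14], which are $\Omega(\log N)$ in the worst case for balls and halfspaces. Iterated-logarithmic bounds for sanitization originate with Beimel, Nissim and Stemmer [5]. They were developed for thresholds and closely related families in [8, 10].

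More is known for learning. Halfspaces can be learned with iterated-logarithmic dependence on the grid size [4, 17, 18, 23], and we claim no improvement on these specialized learners. Together with closure under Boolean operations [1], they give improper learners for semialgebraic families by linearization, at a cost polynomial in the number of monomials. Theorem 1.3 is proper and is polynomial in $k$ and $\log(sD)$. The earlier learners do not yield Theorem 1.1 through the known reduction [7], whose cost grows with the dual Littlestone dimension.

For arbitrary classes, Moran and Yan [21] give a learner nearly linear in the Littlestone dimension. It was conjectured that a polynomial in the VC dimension and an iterated logarithm always suffices. Stemmer and Tsfadia [24] recently refuted this: a class $\mathcal H$ of VC dimension two can require $\Omega(\log\log\log|\mathcal H|)$ examples. Theorem 1.3 shows that the conjectured form does hold for semialgebraic classes, with the description complexity in place of the VC dimension.

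We borrow several ideas:

- Optimizing over small synthetic databases is from [6].
- Aggregating disjoint blocks is from [22], and its combination with interior points is from [23].
- Fixing coordinates one at a time is from [4].
- Discarding candidates at medians is the prune-and-search method [20].
- The recursion on scales and the stable selection in Section 4 adapt those of [5], which treat quasi-concave scores. Already for such scores, an exponential dependence on the iterated logarithm of the range size is necessary [10].

## 2 Aggregating Tame Objectives

We first solve a problem on the line, and then apply the solution once per coordinate.

### 2.1 Three standard tools

**Selection [19].** Among $r$ public alternatives with scores of sensitivity 1, the exponential mechanism is $(\varepsilon_0,0)$-private. With probability $1-\beta_0$, it returns an alternative whose score is within $(2/\varepsilon_0)\ln(r/\beta_0)$ of the best.

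**Composition [13].** An adaptive sequence of at most $Q$ steps is $(\varepsilon,\delta)$-private if each step is
$$\Big(\frac{\varepsilon}{\sqrt{8Q\ln(2/\delta)}},\ \frac{\delta}{2Q}\Big)\text{-private}.$$

**Interior points [10].** For every ordered set of $M$ elements there is an $(\varepsilon_0,\delta_0)$-private algorithm that takes
$$O\Big(\frac{\log^*M}{\varepsilon_0}\,\log^2\frac{\log^*M}{\beta_0\delta_0}\Big)\tag{1}$$
elements of the set. With probability $1-\beta_0$, it returns an element lying weakly between their minimum and maximum. By shuffling the input, we may regard it as a multiset.

### 2.2 Finding a common point

In the next lemma the input is a list of $T$ sets, and privacy is with respect to replacing one set.

**Lemma 2.1.** *Let $\mathcal U$ be a public finite family of subsets of $\mathbb R$, each with at most $K$ boundary points. Put $R=16\lfloor\log K\rfloor+17$ and let $\varepsilon_0\le1/2$. Let $2u$ be a sufficient input size in (1) for $M=K|\mathcal U|+2$, and suppose*
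$$T\ \ge\ 8u+\frac{20R}{\varepsilon_0}\ln\frac3{\beta_0}.$$
*There is an algorithm on $U_1,\dots,U_T\in\mathcal U$ consisting of at most $2R$ steps, each $(2\varepsilon_0,3\delta_0)$-private, with the following property. If some point lies in at least $0.9T$ of the sets, then with probability at least $1-2R\beta_0$ the output lies in more than $T/2$ of them.*

*Proof.* Let $\Gamma$ consist of $\pm\infty$ and all boundary points of members of $\mathcal U$. It is public and has at most $M$ elements. Let $B_j$ be the boundary of $U_j$, and put $h(t)=|\{j:t\in U_j\}|$.

The algorithm maintains a public set $I$, initially $\mathbb R$, which is always an open interval or a single point. It stops after $R$ rounds, or earlier if $I$ becomes a point. It then outputs a point of $I$ chosen by a fixed rule.

Call $j$ *active* if $b_j=|B_j\cap I|$ is positive. The *proposal* of an active $j$ is the $\lceil b_j/2\rceil$-th smallest point of $B_j\cap I$. At most $\lfloor b_j/2\rfloor$ of these points lie strictly on either side of the proposal. Each round has two steps.

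1. Form a list of $2T$ elements of $\Gamma$. Each active index contributes its proposal twice, and each inactive index contributes one $-\infty$ and one $+\infty$. Sort the list and run the interior point algorithm on its middle $2u$ entries. Call the result $z$.
2. Consider the nonempty sets among $I\cap(-\infty,z)$, $I\cap\{z\}$ and $I\cap(z,\infty)$. Score each by the maximum of $h$ on it. Replace $I$ by the one selected by the exponential mechanism with parameter $\varepsilon_0$.

*Privacy.* Replacing one entry of a sorted list shifts a contiguous run of entries by one position. It therefore changes the multiset in a fixed window by at most one replacement. Replacing one set changes two entries, so step 1 is $(2\varepsilon_0,(1+e^{\varepsilon_0})\delta_0)$-private, and $1+e^{\varepsilon_0}\le3$. The scores in step 2 have sensitivity 1.

*Accuracy.* Suppose every step meets its guarantee, which happens with probability at least $1-2R\beta_0$. Each round decreases $\max_I h$ by at most $(2/\varepsilon_0)\ln(3/\beta_0)$. The total decrease is at most $T/10$, so at the end
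$$\max_I h\ge0.8T.\tag{2}$$
If the final $I$ is a point, we are done. Otherwise, we claim that fewer than $T/4$ indices are active at the end.

The number of active indices never increases. If the claim fails, every round therefore begins with $A\ge T/4\ge2u$ active indices. The $2A$ copies of their proposals occupy the middle of the sorted list. At least $A-u$ of these copies are at most $z$, and at least $A-u$ are at least $z$. Hence at least
$$(A-u)/2\ \ge\ A/4\ \ge\ T/16$$
active indices have their proposal on each side of $z$, allowing equality.

If we keep the left part of $I$, every index whose proposal is at least $z$ has $b_j$ reduced to at most $\lfloor b_j/2\rfloor$. The symmetric statement holds for the right part. So each round halves $b_j$ for at least $T/16$ active indices.

An index can be halved at most $\lfloor\log K\rfloor+1$ times before it becomes inactive. Thus $RT/16\le T(\lfloor\log K\rfloor+1)$, contradicting the choice of $R$. This proves the claim.

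An inactive set has no boundary point in the interval $I$, so it either contains $I$ or misses it. By (2), every $t\in I$ has $h(t)>0.8T-T/4>T/2$. □

### 2.3 From one coordinate to many

**Theorem 2.2.** *Let $\mathcal F$ be a public finite family of $K$-tame functions $\mathbb R^p\to[0,1]$, and let $\eta>0$. For some*
$$T=\tilde O\Big(\frac{\sqrt{p\log K}\,\big(\log K+\log^*|\mathcal F|\big)}{\varepsilon}\Big)$$
*there is an algorithm on $f_1,\dots,f_T\in\mathcal F$ that is $(\varepsilon,\delta)$-private with respect to replacing one function and has the following property. Suppose at least $0.9T$ of the functions are within $\eta$ of a function $f^*$ in supremum norm. Then with probability at least $0.99$ the output $\theta$ satisfies*
$$f^*(\theta)\ge\sup f^*-5p\eta .$$

*Proof.* Suppose the prefix $a=(\theta_1,\dots,\theta_{i-1})$ has been released. For $f\in\mathcal F$ define
$$g_f(t)=\sup_b f(a,t,b),\qquad U_f=\{t:\ g_f(t)>\sup g_f-3\eta\}.$$
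By tameness, $U_f$ has at most $K$ boundary points. The family $\mathcal U=\{U_f:f\in\mathcal F\}$ depends only on public information. Obtain $\theta_i$ by applying Lemma 2.1 to $U_{f_1},\dots,U_{f_T}$.

There are at most $2pR$ steps in all. Take
$$\varepsilon_0=\frac{\varepsilon}{8\sqrt{pR\ln(2/\delta)}},\qquad\delta_0=\frac{\delta}{12pR},\qquad\beta_0=\frac1{200pR}.$$
Composition gives $(\varepsilon,\delta)$-privacy, and the total failure probability is at most $0.01$. Substituting these values into (1) and Lemma 2.1 gives the stated $T$. Its dependence on $\mathcal F$ is $O(\log^*|\mathcal F|\cdot(\log\log^*|\mathcal F|)^2)$.

For accuracy, call $j$ *good* if $f_j$ is within $\eta$ of $f^*$. Put $g^*(t)=\sup_b f^*(a,t,b)$. For good $j$, the function $g_{f_j}$ is within $\eta$ of $g^*$. Choose $t^*$ with $g^*(t^*)>\sup g^*-\eta$. Then every good $j$ satisfies
$$g_{f_j}(t^*)>\sup g^*-2\eta\ \ge\ \sup g_{f_j}-3\eta .$$
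So $t^*$ lies in at least $0.9T$ of the sets, as Lemma 2.1 requires.

The output $\theta_i$ lies in more than half of the sets, and hence in $U_{f_j}$ for some good $j$. Therefore
$$g^*(\theta_i)>\sup g_{f_j}-4\eta\ \ge\ \sup g^*-5\eta .$$
Fixing a coordinate thus lowers the best attainable value of $f^*$ by at most $5\eta$. Summing over the $p$ coordinates finishes the proof. □

## 3 Sanitizing and Learning Geometric Ranges

### 3.1 Sampling and tameness

We use two classical facts.

**Fact 3.1.** *If a range family has VC dimension at most $V$, where $V\ge1$, then an independent sample $Z$ of size $r$ from a distribution $P$ satisfies*
$$\mathbb E\sup_w|c_w(Z)-P(c_w)|=O\big(\sqrt{V/r}\big).$$
*The same holds for sampling without replacement from a finite multiset. A semialgebraic family of complexity $(k,s,D)$ has VC dimension $O(k\log(2sD))$.*

See [26] for the first statement and [15] for the last. The second follows from Hoeffding's convex comparison of the two sampling schemes [28], which also holds for vector-valued summands.

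**Fact 3.2 (quantifier elimination [3]).** *Let*
$$S=\{t\in\mathbb R:\ \exists b\in\mathbb R^{m_1}\ \forall w\in\mathbb R^{m_2}\ \ \Psi(t,b,w)\},$$
*where $\Psi$ is a Boolean combination of sign conditions on $\sigma$ real polynomials of degree at most $D$. Then $S$ has at most $(2\sigma D)^{O((m_1+1)(m_2+1))}$ boundary points.*

Indeed, $S$ has a quantifier-free description in which the number and degrees of the polynomials obey this bound. Its boundary lies among the roots of the nonzero ones. The bound does not depend on the coefficients, which is why precision plays no role.

### 3.2 Synthetic data

*Proof of Theorem 1.1.* Let $V=O(k\log(2sD))$ bound the VC dimension. By Fact 3.1, for some $m=O(V/\alpha^2)$, every database has an $m$-point multiset that agrees with it within $\alpha/2$ on all ranges.

Put $p=md$, and identify $\mathbb R^p$ with the $m$-tuples $Y$ of points in $\mathbb R^d$. For a finite multiset $Z$ define
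$$f_Z(Y)=1-\sup_w|c_w(Z)-c_w(Y)| .$$
Then $\sup f_X\ge1-\alpha/2$ for every database $X$.

Set $\eta=\alpha/(10p)$ and $r=\lceil CV/\eta^2\rceil$ for a large constant $C$. Let $\mathcal F=\{f_Z:Z\in\mathcal X^r\}$, so that $|\mathcal F|\le N^r$.

*Tameness.* The supremum defining $f_Z$ ranges over finitely many values. Hence $f_Z(Y)>v$ holds exactly when
$$\forall w\quad|c_w(Z)-c_w(Y)|<1-v .$$
For fixed $Z$ and $v$, this inequality is a Boolean combination of sign conditions on $s(r+m)$ polynomials in $(Y,w)$ of degree at most $D$. By Fact 3.2, every member of $\mathcal F$ is $K$-tame with
$$\log K=O\big(pk\log(2sD(r+m))\big).$$

*The algorithm.* Let $T$ be given by Theorem 2.2, and assume $n\ge Tr$. Choose $T$ disjoint blocks of $r$ positions uniformly at random, independently of the data. Let $Z_1,\dots,Z_T$ be the records in these blocks. Output the result $Y$ of applying Theorem 2.2 to $f_{Z_1},\dots,f_{Z_T}$.

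Changing one record changes at most one of these functions, so the algorithm is $(\varepsilon,\delta)$-private.

*Accuracy.* By Fact 3.1 and Markov's inequality, each block agrees with $X$ within $\eta$ on all ranges, except with probability $1/1000$. By Markov's inequality again, at least $0.9T$ blocks do so, except with probability $0.01$. For each such block, the triangle inequality gives $|f_{Z_j}(Y)-f_X(Y)|\le\eta$ for every $Y$.

Theorem 2.2 with $f^*=f_X$ now shows that, with probability at least $0.98$,
$$f_X(Y)\ \ge\ 1-\alpha/2-5p\eta\ =\ 1-\alpha .$$

*Number of records.* The quantities $p$, $r$ and $\log K$ are polynomial in $d$, $k$, $\log(2sD)$ and $1/\alpha$, and do not depend on $N$. Also $\log^*|\mathcal F|\le\log^*N+\log^*r+O(1)$. Thus $Tr$ has the form claimed. □

*Proof of Theorem 1.2.* A family definable in an o-minimal structure has finite VC dimension. Moreover, every definable family of subsets of $\mathbb R$ has a uniform bound on the number of boundary points [11].

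Repeat the proof of Theorem 1.1. The numbers $m$, $p$ and $r$ are now constants depending on the range family and $\alpha$. The sets in Definition 1.2 form finitely many definable families, with parameters $(Z,a,v)$. So $K$ is also a constant, and a sanitizer exists whenever
$$n\ge C'\,\log^*N\cdot\log^{5/2}\big(\log^*N/\delta\big),$$
where $C'$ depends only on the family, $\alpha$ and $\varepsilon$. Taking $\delta=1/(50n^2)$ gives the upper bound.

Suppose the Littlestone dimension is finite. By [14], all range counts can be privately estimated within $\alpha/2$, from a number of records that is independent of the universe and polylogarithmic in $1/\delta$. Outputting any database that agrees with these estimates within $\alpha/2$ gives an $\alpha$-sanitizer.

Suppose the Littlestone dimension is infinite. By Shelah's theorem (see [2]), for every $N$ there are points $x_1,\dots,x_N$ and ranges $c_1,\dots,c_N$ in the family with $x_i\in c_j$ exactly when $i\le j$. Use these points as the universe. Since $\alpha<1/2$, the least $j$ with $c_j(Y)\ge1/2$ lies between the smallest and largest index in the database whenever $Y$ is accurate. A sanitizer therefore solves the interior point problem. With these privacy parameters, that requires $\Omega(\log^*N)$ records [8]. □

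### 3.3 Proper learning

*Proof of Theorem 1.3.* For a labeled sample $Z$, let $f_Z(w)$ be the fraction of $Z$ classified correctly by $c_w$. Let $f^*(w)$ be the corresponding probability under the example distribution.

If $|Z|=r$, the condition $f_Z(w)>v$ is a Boolean combination of sign conditions on $sr$ polynomials in $w$. Fact 3.2 with $m_2=0$ shows that $f_Z$ is $K$-tame with $\log K=O(k\log(2sDr))$.

For the first bound, take $p=k$, $\eta=\alpha/(5k)$ and $r=O(V/\eta^2)=\tilde O(k^3/\alpha^2)$. Split the sample into $T$ blocks of size $r$. As before, with probability at least $0.99$, at least $0.9T$ of the functions $f_{Z_j}$ are within $\eta$ of $f^*$. Apply Theorem 2.2 with $|\mathcal F|\le(2N)^r$. The excess error is at most $5k\eta=\alpha$, and $T=\tilde O(k(k+\log^*N)/\varepsilon)$.

For the second bound, apply Theorem 1.4, proved below, to $q_X=nf_X$ on the universe $\mathcal X\times\{0,1\}$. With the stated number of examples, its additive loss is at most $\alpha n/2$. Also $f_X$ is within $\alpha/4$ of $f^*$ with probability at least $0.99$. The excess error is again at most $\alpha$. □

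## 4 Scores That Cannot Be Estimated from Blocks

Theorem 1.4 assumes only low sensitivity, so blocks of the database may say nothing about the score. We instead select a scale at which the score is both high and visibly changing. At any one scale, few places have this property. Selecting the scale is a problem of the same kind on an exponentially smaller domain.

### 4.1 Selecting among few positive scores

**Lemma 4.1.** *Let $\varepsilon_0,\delta_0\le1$. Suppose the elements of a public finite set have nonnegative scores $\psi_X$ of sensitivity 1, and at most $J$ scores are positive for every $X$. There is an $(\varepsilon_0,\delta_0)$-private algorithm that returns an element of positive score with probability at least $1-\beta_0$, provided*
$$\max\psi_X\ \ge\ \frac4{\varepsilon_0}\ln\frac{8J}{\varepsilon_0\delta_0\beta_0}.$$

*Proof.* Give each element $x$ of positive score the weight $e^{\varepsilon_0\psi_X(x)/4}$, and give the other elements weight zero. Give a failure symbol the weight $W=8J/(\varepsilon_0\delta_0)$. Sample in proportion to weight. The failure probability is at most $We^{-\varepsilon_0\max\psi_X/4}\le\beta_0$.

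Let $X,X'$ be neighbors. An element that is positive for only one of them has weight at most 2. For either database, such elements have total weight at most $2J=\varepsilon_0\delta_0W/4$, and so total probability at most $\delta_0$. All other weights agree within a factor $e^{\varepsilon_0/4}$. The normalizing sums agree within a factor $e^{\varepsilon_0/4}+\varepsilon_0/4\le e^{\varepsilon_0/2}$. Privacy follows. □

### 4.2 Recursion on scales

A *jump* of a function $\varphi$ on $\{1,\dots,M\}$ is an index $t$ with $\varphi(t)\ne\varphi(t+1)$.

**Lemma 4.2.** *Let $\varphi_X:\{1,\dots,M\}\to[0,\infty)$ have sensitivity 1 and at most $K$ jumps for every $X$. There are $L=\log^*M+O(1)$, a public number*
$$H=2^{O(\log^*M)}\cdot\frac1{\varepsilon_0}\log\frac{2K}{\varepsilon_0\delta_0\beta_0},$$
*and an algorithm consisting of at most $L$ steps, each $(\varepsilon_0,\delta_0)$-private, with the following property. If $\max\varphi_X\ge H$, then with probability at least $1-L\beta_0$ it returns $t$ with $\varphi_X(t)>0$.*

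*Proof.* If $M\le8$, apply Lemma 4.1 directly. Whenever that lemma returns the failure symbol, we substitute a fixed default value.

Otherwise, write $\varphi=\varphi_X$ and extend it to $\mathbb R$: its value at $x$ is $\varphi(\lfloor x\rfloor)$ on $[1,M+1)$, and zero elsewhere. Its set $B$ of discontinuities has at most $K+2$ points. Let $\mathrm{lo}(x,r)$ be the minimum of $\varphi$ on $[x-r,x+r]$, and let $\mathrm{osc}(x,r)$ be its maximum minus its minimum there. Define
$$G(r)=\max_{x\in\mathbb R}\ \min\{\mathrm{lo}(x,r),\ \mathrm{osc}(x,2r)\}.$$
This score has sensitivity 2. We use the scales $r_\ell=2^{\ell-3}$ for $1\le\ell\le M'=\lceil\log M\rceil+3$.

*Some scale has a high score.* Suppose $\varphi(t^*)\ge H$, and put $x^*=t^*+1/2$. Then $\mathrm{lo}(x^*,r_1)\ge H$ and $\mathrm{lo}(x^*,r_{M'})=0$. Take the largest $\ell$ with $\mathrm{lo}(x^*,r_\ell)\ge H/2$. The window of radius $2r_\ell$ contains a value at least $H$ and a value below $H/2$. Hence $G(r_\ell)\ge H/2$.

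*The score of a scale has few jumps.* The values $\mathrm{lo}(x,r)$ and $\mathrm{osc}(x,2r)$ are determined by the position of $x$ relative to the numbers $z\pm r$ and $z\pm2r$, for $z\in B$. So $G(r)$ is determined by the ordering of these $4|B|$ numbers. They are distinct affine functions of $r$, and any two agree for at most one $r$. The ordering therefore changes at no more than $8|B|^2$ values of $r$. It follows that $\ell\mapsto G(r_\ell)$ has at most $K'=16(K+2)^2$ jumps.

*Selecting the scale.* Recurse on
$$\varphi'(\ell)=\tfrac12\max\{G(r_\ell)-H/4,\ 0\},$$
with parameters $M'$, $K'$ and $H'=H/8$. This function has sensitivity 1, and its maximum is at least $H'$ whenever $\max\varphi\ge H$. A successful call returns a scale $r$ with $G(r)>H/4$.

*Selecting the point.* Apply Lemma 4.1 to the integer multiples $x$ of $r$ in $[1,M+1)$, with score
$$\psi(x)=\tfrac12\min\{\varphi(x),\ \mathrm{osc}(x,3r)\}.$$
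This score has sensitivity 1. It is positive only within distance $3r$ of $B$, so we may take $J=7(K+2)$.

Let $x_0$ attain $G(r)>H/4$, and let $x$ be a multiple of $r$ in $[x_0-r,x_0+r]$. Then $\varphi(x)>H/4$, so $x$ is a candidate. Its window of radius $3r$ contains $[x_0-2r,x_0+2r]$, so $\psi(x)>H/8$. When Lemma 4.1 succeeds, it returns a point at which $\varphi$ is positive, and we output the integer part of that point.

The recursion has $\log^*M+O(1)$ levels. At depth $i$, the threshold is $H/8^i$ and the logarithm of the bound on the jumps is $O(2^i\log(2K))$. The stated $H$ therefore meets the requirement of Lemma 4.1 at every level. □

### 4.3 Many coordinates

*Proof of Theorem 1.4.* Choose the coordinates in order. Given the released prefix $a$, put
$$g_X(t)=\max_b q_X(a,t,b).$$
This score has sensitivity 1. It is locally constant outside the boundaries of the $n$ sets $\{t:g_X(t)>v\}$, $v=0,\dots,n-1$. These boundaries contain at most $nK$ points in total.

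Take the union of these points over all $N^n$ databases. This public set cuts $\mathbb R$ into $M\le2nKN^n+1$ points and open intervals, and every $g_X$ is constant on each of them. As a function of the index of the piece, $g_X$ has at most $2nK$ jumps.

Apply Lemma 4.2, with this bound on the jumps, to
$$\varphi_X=\tfrac12\max\{g_X-\max g_X+2H,\ 0\}.$$
This function has sensitivity 1 and maximum exactly $H$. On success, any point of the selected piece has $g_X>\max g_X-2H$. We take a fixed such point as the next coordinate.

There are at most $Q=p(\log^*M+O(1))$ steps in all. Set
$$\varepsilon_0=\frac{\varepsilon}{\sqrt{8Q\ln(2/\delta)}},\qquad\delta_0=\frac{\delta}{2Q},\qquad\beta_0=\frac1{100Q}.$$
The algorithm is $(\varepsilon,\delta)$-private by composition. With probability at least $0.99$, its total loss is at most $2pH$. Since $\log^*M\le\log^*N+\log^*(nK)+O(1)$, this is the bound claimed. □

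Our results settle the dependence on precision up to factors of $\log\log^*N$, but the polynomial factors are far from the known lower bounds. The main question they leave is whether $\tilde O(k\log^*N)$ examples suffice to learn every $k$-parameter semialgebraic family at constant accuracy and privacy.
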